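\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newcommand{\mmp}{\mathbb{P}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mq}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Isomorphisms of Markov Shifts that Preserve Stable and Unstable Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify finite-state Markov shifts up to measure-theoretic
isomorphisms that preserve stable and unstable sets, a notion due to
K.~Schmidt. A complete invariant consists of the group generated by
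the lengths and weights of cycles, together with a mean vector and a
covariance matrix on this group. In particular, the $\beta$-function
is not an invariant. We also prove that the third cumulant of the
information is preserved when the two pasts are at finite entropy
distance. For chains with a discrete cycle group this completes the
classification up to such isomorphisms.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: 37A35, 37B10, 60J10, 60K05

\section{Introduction and main results}

Let $P$ and $Q$ be finite irreducible stochastic matrices, neither of
which is a permutation matrix. Let $x=(x_n)_{n\in\mz}$ be the
stationary Markov chain with transition matrix $P$, and let $T$ be
the left shift. An \emph{isomorphism} is an a.s.\ invertible
measurable map $\phi$ that commutes with $T$ and is such that
$y:=\phi(x)$ is the stationary chain with transition matrix $Q$. We
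write $x^-:=(x_n)_{n\le0}$ and $x^+:=(x_n)_{n\geq0}$.

Two sequences lie in the same \emph{stable set} if they agree at all
sufficiently large positive indices, and in the same \emph{unstable
set} if they agree at all sufficiently large negative ones. An
isomorphism is \emph{hyperbolic structure preserving} \cite{Sch86},
or \emph{hyperbolic} for short, if there is a set of full measure any
two points of which lie in the same stable (unstable) set if and only
if their images do. It is \emph{$\varepsilon$-bounded}, see
\cite{Bowen,Parry78}, if for each $\varepsilon>0$ there is an $L$
such that, for all $n\geq0$, the word $(y_0,\ldots,y_n)$ equals a
function of $(x_{-L},\ldots,x_{n+L})$ with probability at least
$1-\varepsilon$, and if the same holds with $x$ and $y$ exchanged.

For random elements $\xi$ and $\eta$, let $I(\xi|\eta)\in[0,\infty]$
be minus the logarithm of the mass that the conditional law of $\xi$
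given $\eta$ assigns to the observed value of $\xi$. The distance
between the two pasts is measured by
\[
D~:=~I(y^-|x^-)+I(x^-|y^-).
\]
Integrability conditions on $D$ go under the name of
quasi-regularity, see \cite[Chapter II]{PT}. Here we call $\phi$
\emph{quasi-regular} if $\me D<\infty$, that is, if the pasts are at
finite entropy distance.

This paper determines which pairs of chains admit a hyperbolic or an
$\varepsilon$-bounded isomorphism, and studies how integrable $D$ can
be made.

Without any restriction on $\phi$, entropy and period are complete
invariants \cite{FO,ASS}. They remain so if $\phi$ has to be
finitary, that is, a homeomorphism after the removal of null sets
\cite{KS}. The restrictions above bring further invariants. For a
path $w=(i_0,\ldots,i_n)$ of length $|w|=n$ and probability
$P(w):=\prod_{j=1}^nP(i_{j-1},i_j)>0$, define the \emph{type}
\[
t(w)~:=~(|w|,-\log P(w))~\in~\mz\times\mr .
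\]
The two coordinates of $\gamma\in\mz\times\mr$ are denoted by
$\ell(\gamma)$ and $\iota(\gamma)$. A \emph{cycle} is a path with
$n\geq1$ and $i_0=i_n$. Let $\Pi_P(\gamma)$ be the sum of $P(w)$ over
all cycles of type $\gamma$, and let the \emph{cycle group} $G_P$ be
the group generated by the types of cycles. It is isomorphic to
$\mz^{d+1}$ for some $d\geq0$, and it is discrete in $\mz\times\mr$
iff $d\leq1$. For aperiodic $P$ it carries the same information as
the group $\Delta_P$ of Krieger \cite{Krieger} together with the
coset $c_P\Delta_P$ of Parry and Schmidt \cite{PS}. On the space
$\operatorname{Hom}(G_P,\mr)\cong\mr^{d+1}$ of all homomorphisms,
continuous or not, define
\[
K_P(\theta)~:=~\limsup_{n\to\infty}\frac1n\log
\sum_{\ell(\gamma)=n}\Pi_P(\gamma)e^{\theta(\gamma)} .
\]
This function is real analytic. Its restriction to one line gives
Tuncel's $\beta$-function \cite{Tuncel}, the spectral radius
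$\beta_P(s)$ of the matrix $(P(i,j)^s)$:
\[
K_P(s\iota)~=~\log\beta_P(1-s)
~=~h_Ps+\sigma_P^2\frac{s^2}{2}+\kappa_P\frac{s^3}{6}+O(s^4).
\]
Here $h_P$ is the entropy, $\sigma_P^2$ the information variance and
$\kappa_P$ the third cumulant of the information.

The use of $\sigma_P^2$ as an invariant goes back to Bowen
\cite{Bowen} and to Fellgett and Parry \cite{FP}. Schmidt
\cite{Sch86} showed that finitary isomorphisms with finite expected
code lengths are hyperbolic, and that invariants of the kind
$\Delta_P$ and $c_P\Delta_P$ belong to the hyperbolic structure. In
\cite{Sch87} he obtained the following result for the
$\beta$-function.

\begin{prop}\label{prop:Schmidt}
If there is an isomorphism that is both finitary and hyperbolic, then
$\beta_P=\beta_Q$.
\end{prop}

To our knowledge, it has remained open whether the word `finitary'
can be dropped here, and no complete invariant for hyperbolic
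isomorphism has been known. The sufficient condition of Mouat and
Tuncel \cite{MT} produces finitary codes with finite expected code
lengths and therefore entails $\beta_P=\beta_Q$; see
\cite[Section 9]{Boyle} for that classification problem. A related
recent result is due to Nicoara and Popa \cite{NP}: for Bernoulli
shifts, entropy is a complete invariant if $\phi$ only has to respect
changes of finitely many coordinates that keep the probability fixed.

We say that $P$ and $Q$ \emph{agree to order $k$} if $G_P=G_Q$ and
\[
K_P(\theta)-K_Q(\theta)~=~O(|\theta|^{k+1}),\qquad\theta\to0 .
\]
Thus agreement to order two means equality of the cycle groups, of
the mean vectors $\nabla K(0)$ and of the covariance matrices
$\nabla^2K(0)$.

\begin{thm}\label{main1}
The following conditions are equivalent:
\begin{gather}
\text{there is a hyperbolic isomorphism;}\label{c:hyp}\\
\text{there is an $\varepsilon$-bounded isomorphism;}\label{c:bdd}\\
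\sum_{n\geq1}\frac1n\sum_{\ell(\gamma)=n}
|\Pi_P(\gamma)-\Pi_Q(\gamma)|~<~\infty;\label{c:ser}\\
\text{$P$ and $Q$ agree to order two.}\label{c:two}
\end{gather}
\end{thm}

It follows that Proposition \ref{prop:Schmidt} fails for non-finitary
maps, already for Bernoulli shifts (Example \ref{ex1}). On the other
hand, the classical invariants $G_P$, $h_P$ and $\sigma_P^2$ are not
complete (Example \ref{ex3}).

The second theorem deals with the moments of $D$. The first assertion
of part (b) is essentially known \cite[Chapter II]{PT}.

\begin{thm}\label{main2}
\begin{itemize}
\item[(a)] If $P$ and $Q$ agree to order $k\geq2$, then there is a
hyperbolic isomorphism with $\me D^p<\infty$ for all $0<p<k-1$.
\item[(b)] If $D<\infty$ a.s.\ for some isomorphism, then $G_P$ and
$G_Q$ have the same closure in $\mz\times\mr$, $h_P=h_Q$ and
$\sigma_P^2=\sigma_Q^2$. If $\me D<\infty$, then also
$\kappa_P=\kappa_Q$.
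\end{itemize}
\end{thm}

By part (b), the range $p<1$ in part (a) cannot be enlarged for
$k=2$. If $G_P$ is discrete, then equality of the closures means
$G_P=G_Q$. Moreover, $\ell$ and $\iota$ then span
$\operatorname{Hom}(G_P,\mr)$, and $K_P(\theta+s\ell)=K_P(\theta)+s$.
Hence the two parts of Theorem \ref{main2} match and give the next
result. It applies, for instance, when all positive entries of $P$
are powers of one number.

\begin{cor}\label{cor}
Assume that $G_P$ is discrete. A hyperbolic isomorphism exists iff
\[
(G_P,h_P,\sigma_P^2)=(G_Q,h_Q,\sigma_Q^2).
\]
A quasi-regular isomorphism exists iff, in addition,
$\kappa_P=\kappa_Q$.
\end{cor}

For non-discrete $G_P$ there is a gap between the two parts of
Theorem \ref{main2}, and we do not classify quasi-regular
isomorphism in that case. Theorem \ref{main1} has no such
restriction.

The isomorphisms are built by removing loops from two prefix codes
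until the codes match. This operation is Lazard elimination
\cite[Chapter 8]{BPR}. The idea of iterating it in order to equalize
the loop counts of two Markov shifts is due to Boyle, Buzzi and
G\'omez \cite{BBG}, who treated unweighted counts that are
exponentially close; see also \cite{Gomez}. We show that, for a
measurable isomorphism, it is enough that the harmonic renewal
measures of the two codes differ by a finite measure. This is what
\eqref{c:ser} expresses.

Section \ref{sec:proofs} contains the proofs of Theorems \ref{main1}
and \ref{main2}, and Section \ref{sec:ex} the examples.

\section{Proofs of the main results}\label{sec:proofs}

The letters $C,c$ denote positive constants that may change from line
to line, and $N$ bounds the number of states of both chains. Fix a
base state $o$ of $P$ and, for each state $i$, a path from $o$ to
$i$, whose type we call $b_P(i)$. For $P(i,j)>0$ put
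\[
\zeta_P(i,j)~:=~b_P(i)+t(i,j)-b_P(j),
\]
and write $\zeta_P(x):=\zeta_P(x_0,x_1)$. Appending a path from $j$
to $o$ shows that $\zeta_P(i,j)\in G_P$. The sum of $\zeta_P$ around
a cycle is the type of the cycle. Hence $K_P(\theta)$ is the
logarithm of the spectral radius of
$(P(i,j)e^{\theta(\zeta_P(i,j))})$. The same notation is used for
$Q$.

We need some standard facts on finite irreducible chains, which come
from the spectral method of Nagaev \cite{Nagaev}; see also \cite{HH}.
Let $V(i,j)$ be real and $S_n:=\sum_{j=0}^{n-1}V(x_j,x_{j+1})$. Let
$m,\sigma^2,\kappa$ be the first three derivatives at $s=0$ of the
logarithm of the spectral radius of $(P(i,j)e^{sV(i,j)})$. Then
$(S_n-nm)/\sqrt n$ is asymptotically centred normal with variance
$\sigma^2$. If $\sigma^2=0$, then $V-m$ sums to zero around every
cycle. Furthermore,
\begin{gather}
\mmp\{|S_j-jm|>\sqrt n\log n\}~\leq~Ce^{-c\log^2n},
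\qquad 0\leq j\leq n,\label{chernoff}\\
\me e^{\ii(S_n-nm)/\sqrt n}~=~e^{-\sigma^2/2}
\Big(1-\frac{\ii\kappa}{6\sqrt n}\Big)+O(1/n).\label{edgeworth}
\end{gather}

A \emph{copy of $x$ given $x^+$} is a sequence $x'$ such that $x$ and
$x'$ are conditionally i.i.d.\ given $x^+$. The next two lemmas also
hold with the direction of time reversed.

\begin{lem}\label{lem:stable}
For an isomorphism $\phi$, we have $I(y^+|x^+)<\infty$ a.s.\ iff
there is a set of full measure on which $\phi$ maps points of one
stable set to points of one stable set.
\end{lem}

\begin{proof}
If such a set exists, then the conditional law of $y^+$ given $x^+$
is carried by a single class of eventually equal sequences. Such a
class is countable, so $I(y^+|x^+)<\infty$ a.s.

Conversely, let $x'$ be a copy of $x$ given $x^+$, and
$y':=\phi(x')$. By stationarity,
\[
\mmp\{y_j=y'_j\text{ for all }j\geq n\}
~=~\me\exp\big(-I(y^+|(x_j)_{j\geq-n})\big).
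\]
Given $x^+$, the sequence $y^+$ takes countably many values and is a
function of $x$. By martingale convergence the right-hand side tends
to $1$. Thus $y$ and $y'$ a.s.\ lie in the same stable set. By
stationarity again, almost every $x$ has the following property: for
every $n$, the conditional law given $(x_j)_{j\geq n}$ is carried by
points whose images lie in the stable set of $\phi(x)$. If two points
with this property agree from some index $n$ on, they share that
conditional law, and so their images lie in one stable set.
\end{proof}

For a hyperbolic $\phi$, the conditional laws given $(x^+,y^+)$ are
therefore normalized restrictions both of those given $x^+$ and of
those given $y^+$, and likewise for the pasts. So non-singularity
along stable and unstable sets is automatic and need not be part of
the definition.

The second lemma is a well-known argument of Liv\v sic type.

\begin{lem}\label{lem:Livsic}
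Let $J=J(x)$ take values in an abelian group with a separable
invariant metric, and let $x'$ be a copy of $x$ given $x^+$. Then
$J(T^nx)-J(T^nx')\to0$ in probability as $n\to\infty$. If $J-J\circ T$
is a function of $(x_0,x_1)$, then $J$ is a.s.\ a function of $x_0$.
\end{lem}

\begin{proof}
Approximate $J$ in probability by a function of
$(x_{-L},\ldots,x_L)$. The sequences $T^nx$ and $T^nx'$ both have the
law of $x$, and they agree on $[-L,L]$ for $n\geq L$. This gives the
first claim. Under the additional assumption,
$J(x)-J(x')=J(T^nx)-J(T^nx')$ for all $n\geq0$, so $J$ is a function
of $x^+$. In the same way it is a function of $x^-$. It remains to
recall that $x^+$ and $x^-$ are independent given $x_0$.
\end{proof}

Finally, we recall the cocycle equation, cf.\ \cite{Parry78,PT}.
Assume that $D<\infty$ a.s. Expanding $I(x_1,y_1,y^-|x^-)$ by the
chain rule in two ways gives
\[
-\log P(x_0,x_1)+I(y^-|x^-)\circ T~=~I(y^-|x^-)+I(x_1,y_1|x^-,y^-).
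\]
Subtract the same identity with $x$ and $y$ exchanged. With
$g:=I(y^-|x^-)-I(x^-|y^-)$ we obtain
\begin{equation}\label{cob}
-\log P(x_0,x_1)+\log Q(y_0,y_1)~=~g-g\circ T .
\end{equation}
Equivalently, with $J:=(0,g)+b_P(x_0)-b_Q(y_0)\in\mz\times\mr$,
\begin{equation}\label{cobJ}
\zeta_P(x)-\zeta_Q(y)~=~J-J\circ T .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
\eqref{c:bdd} $\Rightarrow$ \eqref{c:hyp}. Fix $\varepsilon$ and the
corresponding $L$. Let $M_n$ be the largest conditional probability
of a value of $(y_0,\ldots,y_n)$ given $(x_j)_{j\geq-L}$. Then
$\me M_n\geq1-\varepsilon$. As the alphabet is finite, $M_n$
decreases to the mass of the largest atom of the conditional law of
$y^+$. Hence, with probability at least $1-\varepsilon$,
\[
I(y^+|x^+)~\leq~I(x_{-L},\ldots,x_{-1}|x^+)+I(y^+|(x_j)_{j\geq-L})
~<~\infty .
\]
Thus $I(y^+|x^+)<\infty$ a.s. The same argument applies to
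$I(x^+|y^+)$ and to the pasts, and Lemma \ref{lem:stable} gives
\eqref{c:hyp}.

\medskip\noindent
\eqref{c:hyp} $\Rightarrow$ \eqref{c:two}. By Lemma \ref{lem:stable},
$D<\infty$ a.s., so \eqref{cobJ} holds. We first show that $J$ lies
a.s.\ in one coset of the countable group $G:=G_P+G_Q$. Let $x'$ be a
copy of $x$ given $x^+$, and $y':=\phi(x')$. Then
\[
J(x)-J(x')~=~J(T^nx)-J(T^nx')
+\sum_{j=0}^{n-1}\big(\zeta_Q(T^jy')-\zeta_Q(T^jy)\big).
\]
Since $y$ and $y'$ lie in one stable set, the sum is eventually
constant in $n$. By Lemma \ref{lem:Livsic}, $J(x)-J(x')\in G$ a.s.
The same holds for copies given the past.

Now let $x$ and $x''$ be conditionally i.i.d.\ given $x_0$. Comparing
both with the sequence that has the future of $x$ and the past of
$x''$, we get $J(x)-J(x'')\in G$ a.s. So on each event $\{x_0=i\}$
the variable $J$ lies in one coset of $G$. By \eqref{cobJ} and
irreducibility, the coset does not depend on $i$. After subtracting a
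constant we may assume that $J\in G$.

Reduce \eqref{cobJ} modulo $G_Q$ and apply Lemma \ref{lem:Livsic} to
the discrete group $G/G_Q$. It shows that $J$ modulo $G_Q$ is a
function of $x_0$. Summation around cycles gives $G_P\subset G_Q$,
and by symmetry $G_P=G_Q=G$. For $\theta\in\operatorname{Hom}(G,\mr)$,
the $n$th partial sums of $\theta(\zeta_P(T^jx))$ and of
$\theta(\zeta_Q(T^jy))$ differ by $\theta(J)-\theta(J)\circ T^n$,
which is tight. By the central limit theorem they have the same
asymptotic mean and variance. So the first two derivatives of $K_P$
and $K_Q$ at $0$ agree in every direction.

\medskip\noindent
\eqref{c:two} $\Rightarrow$ \eqref{c:ser}. Let $\delta_n$ be the
$n$th term of the series in \eqref{c:ser}. With a view to Theorem
\ref{main2}, we prove that agreement to order $k\geq2$ implies
\begin{equation}\label{delta}
\delta_n~=~O\big(n^{-(k+1)/2}(\log n)^d\big).
\end{equation}
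Let $G:=G_P=G_Q$. Then $\ell(G)=\nu\mz$, where $\nu$ is the common
period, and only multiples $n$ of $\nu$ matter. Choose a homomorphism
$a:G\to\mz^d$ such that $(\ell,a)$ maps $G$ isomorphically onto
$\nu\mz\times\mz^d$. For $z\in\mathbb C^d$, let $P_z$ be the matrix
$(P(i,j)e^{z\cdot a(\zeta_P(i,j))})$. Then
\[
\tr P_z^n~=~\sum_{\ell(\gamma)=n}\Pi_P(\gamma)e^{z\cdot a(\gamma)} .
\]
Uniformly for $z$ near $0$ this equals
$\nu\lambda_P(z)^n+O(e^{-cn})$, where $\lambda_P(z)$ is the analytic
continuation of the eigenvalue $1$.

Let $v\in[-\pi,\pi]^d\setminus\{0\}$. If $P_{\ii v}$ had spectral
radius $1$, then by Wielandt's theorem it would be diagonally
conjugate to $\omega P$ with $|\omega|=1$. This would give
$e^{\ii v\cdot a}=\omega^{\ell}$ on $G$, which is impossible because
$a(\ker\ell)=\mz^d$. For the same reason no non-zero linear form in
$a$ is proportional to $\ell$, so the Hessian of $\log\lambda_P$ at
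$0$ is positive definite. Hence
$|\lambda_P(\ii v)|\leq e^{-c|v|^2}$ for small $v$. All this holds
for $Q$ too, and
$\lambda_P(\ii v)-\lambda_Q(\ii v)=O(|v|^{k+1})$. Consequently,
\[
|\tr P_{\ii v}^n-\tr Q_{\ii v}^n|
~\leq~Cn|v|^{k+1}e^{-cn|v|^2}+Ce^{-cn},\qquad v\in[-\pi,\pi]^d .
\]
By Fourier inversion,
$|\Pi_P(\gamma)-\Pi_Q(\gamma)|\leq Cn^{1-(k+1+d)/2}$ whenever
$\ell(\gamma)=n$. We use this bound for the
$O((\sqrt n\log n)^d)$ types with
$|a(\gamma)-n\nabla\lambda_P(0)|_\infty\leq\sqrt n\log n$. By
\eqref{chernoff}, the other types have total mass
$O(e^{-c\log^2n})$ under both $\Pi_P$ and $\Pi_Q$. This proves
\eqref{delta}.

\medskip\noindent
\eqref{c:ser} $\Rightarrow$ \eqref{c:bdd}. We proceed in four steps.

\smallskip\noindent
\emph{Step 1. Codes.} A \emph{loop} is a cycle that starts at the
base state. The \emph{law} of a set $\cA$ of loops is the measure on
$\mz\times\mr$ that puts mass $P(w)$ at $t(w)$ for each $w\in\cA$. We
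call $\cA$ a \emph{code} if its law has mass $1$ and no element is a
proper initial segment of another. Convolution is written as a
product, $1$ is the unit mass at the origin, and $[f]_n$ is the
restriction of $f$ to $\{\ell=n\}$. Identities between measures are
understood as identities of formal series graded by length. The
harmonic renewal measure of $f$ is
\[
H(f)~:=~\sum_{j\geq1}\frac{f^j}{j}~=~-\log(1-f).
\]

Let $\cA$ be a code with law $f$, and let $R\subset\cA$ have law $r$
of mass less than $1$. \emph{Removing $R$} means passing to the set
of all concatenations $w_1\cdots w_jw$ with $j\geq0$,
$w_1,\ldots,w_j\in R$ and $w\in\cA\setminus R$. This is again a code.
Its law is $f'=(1-r)^{-1}(f-r)$, so that
\begin{equation}\label{removal}
1-f'~=~(1-f)(1-r)^{-1},\qquad H(f')~=~H(f)-H(r).
\end{equation}

Let $\cA_0$ be the code of first-return loops, with law $f_0$. Let
$M$ be the matrix whose $(i,j)$ entry is the mass $P(i,j)$ placed at
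$t(i,j)$, and let $M_*$ be $M$ with the base state deleted. By
Cramer's rule, $1-f_0=\det(1-M)/\det(1-M_*)$. Taking logarithms,
\[
[H(f_0)]_n~=~\frac{\tr M^n-\tr M_*^n}{n}.
\]
Here $\tr M^n=[\Pi_P]_n$ has mass at most $N$, and $\tr M_*^n$ has
exponentially small mass.

Since $P$ is not a permutation matrix, $\cA_0$ has at least two
elements. Remove a set $R_0$ consisting of one of them. The resulting
code $\cA_1$ contains loops of unbounded length, and its law $f_1$
has exponential tails. By \eqref{removal}, $[H(f_1)]_n$ has mass at
most $N/n$ and differs from $[\Pi_P]_n/n$ by $O(e^{-cn})$ in total
variation. Define $\cB_1$ and $\tilde f_1$ from $Q$ in the same way.

\smallskip\noindent
\emph{Step 2. Equalizing the codes.} Suppose that the laws $f_n$ and
$\tilde f_n$ of $\cA_n$ and $\cB_n$ coincide on $\{\ell<n\}$. In both
chains every loop of type $\gamma$ has probability
$e^{-\iota(\gamma)}$. For each $\gamma$ with $\ell(\gamma)=n$,
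compare the numbers of loops of type $\gamma$ in $\cA_n$ and in
$\cB_n$, and select the surplus from the code that has more. This
defines sets $R_n\subset\cA_n$ and $\tilde R_n\subset\cB_n$, with
laws $r_n,\tilde r_n$ and masses $\rho_n,\tilde\rho_n$. Removing
them gives $\cA_{n+1}$ and $\cB_{n+1}$.

Loops longer than $n$ are retained. So all these codes contain loops
of unbounded length, and $\rho_n,\tilde\rho_n<1$ as required. The new
loops are longer than $n$, so $f_{n+1}$ and $\tilde f_{n+1}$ coincide
on $\{\ell\leq n\}$.

By \eqref{removal}, $r_n\leq[H(f_n)]_n\leq[H(f_1)]_n$, and similarly
for $\tilde r_n$. Thus $\rho_n,\tilde\rho_n\leq N/n$, and all these
masses are bounded by some $\vartheta<1$. For $j\geq2$, the measure
$[f_n^j]_n$ involves only lengths below $n$. Therefore
\begin{align*}
r_n-\tilde r_n&=[f_n-\tilde f_n]_n~=~[H(f_n)-H(\tilde f_n)]_n\\
&=[H(f_1)-H(\tilde f_1)]_n
-\sum_{j\geq2,\ j|n}\frac{r_{n/j}^{\,j}-\tilde r_{n/j}^{\,j}}{j}.
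\end{align*}
As $r_n$ and $\tilde r_n$ have disjoint supports,
\begin{equation}\label{rec}
\rho_n+\tilde\rho_n~\leq~\delta_n+Ce^{-cn}
+\sum_{j\geq2,\ j|n}\big(\rho_{n/j}^{\,j}+\tilde\rho_{n/j}^{\,j}\big).
\end{equation}
If $\rho_n+\tilde\rho_n=O(n^{-\alpha})$, then the $j$th term of the
last sum is at most $C(j/n)^{2\alpha}\vartheta^{j-2}$. Hence
\begin{equation}\label{boot}
\rho_n+\tilde\rho_n=O(n^{-\alpha})\quad\Longrightarrow\quad
\rho_n+\tilde\rho_n\leq\delta_n+O(n^{-2\alpha}).
\end{equation}
Taking $\alpha=1$ and using \eqref{c:ser}, we conclude that
\begin{equation}\label{summable}
\sum_{n\geq1}(\rho_n+\tilde\rho_n)~<~\infty .
\end{equation}

Let $\cA$ and $\cB$ consist of the loops that belong to $\cA_n$ and
$\cB_n$, respectively, for all large $n$. They contain equally many
loops of each type, and in neither set is a loop a proper initial
segment of another. Let $F_n$ be the total probability of the loops
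of length $n$ in $\cA$, and let $\hat f_1(z)$ be the generating
function of the length under $f_1$. By \eqref{removal},
\begin{equation}\label{tails}
\sum_{n\geq0}(1-F_1-\cdots-F_n)z^n
~=~\frac{1-\hat f_1(z)}{1-z}\prod_{n\geq1}\frac1{1-\rho_nz^n}.
\end{equation}
By \eqref{summable} the coefficients on the right are summable. So
$\cA$ and $\cB$ are codes, with a finite mean length
$\bar n:=\sum_nnF_n$.

\smallskip\noindent
\emph{Step 3. The isomorphism.} Let $\cC_0:=\{j\in\mz:x_j=o\}$. The
consecutive points of a subset of $\cC_0$ cut $x$ into loops, which
we call its blocks. For $n\geq0$, obtain $\cC_{n+1}$ from $\cC_n$ by
deleting every point at which a block belonging to $R_n$ ends.

We check by induction that $\cC_n$ is a shift-equivariant set,
a.s.\ unbounded in both directions, that its blocks lie in $\cA_n$,
and that $\{0\in\cC_n\}$ is determined by $x^-$. Assume this for some
$n$. By the Markov property, given $0\in\cC_n$, the blocks to the
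right of $0$ are i.i.d.\ and equal $w\in\cA_n$ with probability
$P(w)$. The conditioned law is invariant under the shift to the next
point of $\cC_n$, so the whole two-sided sequence of blocks is i.i.d.
The claims for $n+1$ follow. Moreover, with $\rho_0$ the mass of
$R_0$,
\[
\mmp\{0\in\cC_{n+1}\}~=~(1-\rho_n)\,\mmp\{0\in\cC_n\}.
\]

By \eqref{summable}, the set $\cC:=\bigcap_n\cC_n$ contains $0$ with
positive probability. By ergodicity it is a.s.\ unbounded in both
directions. Consecutive points of $\cC$ are consecutive in $\cC_n$
for large $n$, so the blocks of $\cC$ lie in $\cA$. The event
$\{0\in\cC\}$ is determined by $x^-$. As before, given this event,
the blocks are i.i.d.\ with law $(P(w))_{w\in\cA}$. In other words,
the chain is the Kakutani tower over this i.i.d.\ sequence, the
height being the length of the current block. The same holds for $Q$
and $\cB$.

Choose a type preserving bijection $\psi:\cA\to\cB$, and let $\phi$
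replace each block $w$ of $\cC$ by $\psi(w)$ in the same position.
Since $\psi$ preserves lengths and probabilities, $\phi$ is an
isomorphism of the two towers, hence of the two chains. Its inverse
is built from $\psi^{-1}$ in the same way.

\smallskip\noindent
\emph{Step 4. Boundedness.} Let $-\tau$ be the last point of $\cC$ in
$(-\infty,0]$. For large $L$, with probability at least
$1-\varepsilon/2$ we have $\tau\leq L$ and $\tau$ equals a fixed
function of $(x_{-L},\ldots,x_0)$. Once $\tau$ is known, the
subsequent blocks are read off from left to right, because $\cA$ is a
code. For large $L$, the set $\cC$ meets $[n,n+L]$ with probability
at least $1-\varepsilon/2$, whatever $n$ is. On these two events the
procedure recovers $(y_0,\ldots,y_n)$ from
$(x_{-L},\ldots,x_{n+L})$. The same applies to $\phi^{-1}$, and
\eqref{c:bdd} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
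(a) We use the construction above, which yields a hyperbolic
isomorphism for every choice of $\psi$. By \eqref{delta} and repeated
use of \eqref{boot}, $\rho_n=O(n^{-\alpha})$ for all
$\alpha<(k+1)/2$. Let $0<s<(k-1)/2$. The norm $\sum_n|c_n|(1+n)^s$ on
power series $\sum_nc_nz^n$ is submultiplicative, and the $n$th
factor of the product in \eqref{tails} has norm at most
$1+C\rho_nn^s$. Therefore
\begin{equation}\label{moment}
\sum_{n\geq1}n^{1+s}F_n~<~\infty,\qquad 0<s<(k-1)/2 .
\end{equation}

Order the states of each chain, and let $\psi$ preserve the
lexicographic order within each type, as in enumerative coding
\cite{Cover}. Write $w_{[j]}$ for the first $j$ steps of a path $w$.
Let $W$ be the block that starts at $-\tau$. Then
\[
\mmp\{W=w,\ \tau=j\}~=~P(w)/\bar n,\qquad w\in\cA,\ 0\leq j<|w| .
\]
The past $x^-$ determines $\tau$, $W_{[\tau]}$ and all earlier
blocks. Together with $\psi(W)_{[\tau]}$ it determines $y^-$. Hence
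\begin{equation}\label{split}
I(y^-|x^-)~\leq~I\big(t(W)\,\big|\,x^-\big)
+I\big(\psi(W)_{[\tau]}\,\big|\,x^-,t(W)\big).
\end{equation}
Paths of length $n$ have at most $(n+1)^{N^2}$ types. Summing over
the types whose conditional probability is below
$e^{-u}(n+1)^{-N^2-2}$, we get
\[
\mmp\big\{I(t(W)|x^-)>u+(N^2+2)\log(|W|+1)\big\}~\leq~e^{-u},
\qquad u>0 .
\]
In view of \eqref{moment}, the first term on the right of
\eqref{split} has all moments.

Identify the loops of a given type in $\cA$, and those in $\cB$, with
their lexicographic ranks. For $w\in\cA$ and $j<|w|$, the loops of
type $t(w)$ in $\cA$ that begin with $w_{[j]}$ form an interval $A$
of ranks. Those in $\cB$ that begin with $\psi(w)_{[j]}$ form an
interval $B$. Put
\[
\Lambda(w,j)~:=~\log\frac{\#A}{\#(A\cap B)}~\leq~|w|\log N .
\]
Given $x^-$ and $t(W)$, the block $W$ is uniformly distributed on the
corresponding interval $A$. So the second term on the right of
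\eqref{split} equals $\Lambda(W,\tau)$.

Fix $n\geq2$ and $j<n$, and set $L:=\sqrt n\log n$ and $h:=h_P=h_Q$.
Call a path of length $j$ from the base state \emph{typical} if its
probability lies between $e^{-jh-L}$ and $e^{-jh+L}$. The loops of a
code that extend a given path have total probability at most that of
the path. By \eqref{chernoff}, the loops $w\in\cA$ of length $n$ for
which $w_{[j]}$ or $\psi(w)_{[j]}$ is not typical thus have total
probability $O(e^{-c\log^2n})$.

Now fix a type $\gamma$ of length $n$. At most $e^{jh+L}$ intervals
$A$, and at most as many intervals $B$, come from typical paths.
Their non-empty intersections are disjoint, and each shares its left
endpoint with one of these intervals. So there are at most
$2e^{jh+L}$ such intersections. Those with
$e^{-\iota(\gamma)}\#(A\cap B)<e^{-jh-2L}$ carry total probability at
most $2e^{-L}$. On all the others $\Lambda\leq3L$, because
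$e^{-\iota(\gamma)}\#A\leq e^{-jh+L}$. Summing over the types,
\[
\sum_{w\in\cA,\,|w|=n}P(w)\Lambda(w,j)^p
~\leq~(3L)^pF_n+Cn^p\big(e^{-c\log^2n}+(n+1)^{N^2}e^{-L}\big).
\]
For $p<k-1$, the sum of the right-hand side over $j<n$ and over $n$
is finite by \eqref{moment}. Thus $\me I(y^-|x^-)^p<\infty$. The
construction is symmetric in $P$ and $Q$, so $\me D^p<\infty$.

\medskip\noindent
(b) Equality of the entropies and of the variances follows from
\eqref{cob} and the central limit theorem. Let $\chi$ be a continuous
character of $\mz\times\mr$ that is trivial on $G_Q$. By
\eqref{cobJ}, $\chi(J)/\chi(J\circ T)=\chi(\zeta_P(x))$. By Lemma
\ref{lem:Livsic}, $\chi(J)$ is a function of $x_0$, and multiplying
around cycles shows that $\chi$ is trivial on $G_P$. By symmetry the
two groups have the same annihilator, hence the same closure.

Now assume that $\me D<\infty$, so that $g$ is integrable. Let $Z_n$
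and $\tilde Z_n$ be the random variables under the expectation in
\eqref{edgeworth} for $V=-\log P$ along $x$ and for $V=-\log Q$ along
$y$, respectively. By \eqref{cob},
\[
Z_n~=~\tilde Z_n\exp\big(\ii(g-g\circ T^n)/\sqrt n\big).
\]
The variables $g-g\circ T^n$ are uniformly integrable, and
$|e^{\ii u}-1-\ii u|\leq\min(u^2,2|u|)$. Hence
\begin{equation}\label{third}
\sqrt n\,(\me Z_n-\me\tilde Z_n)
~=~\ii\,\me\big[(g-g\circ T^n)\tilde Z_n\big]+o(1).
\end{equation}
We show that the right-hand side tends to $0$ by the averaging
argument familiar from mixing limit theorems \cite{Eagleson}. Since
$|\tilde Z_n\circ T^j-\tilde Z_n|\leq Cj/\sqrt n$, stationarity
allows us to replace $g$ in \eqref{third} by
$g_L:=L^{-1}\sum_{j=0}^{L-1}g\circ T^j$ at a cost of $O(L/\sqrt n)$.
The resulting expectation is at most $2\me|g_L-\me g|$ in absolute
value, and this tends to $0$ as $L\to\infty$ by the ergodic theorem.
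By \eqref{edgeworth}, the left-hand side of \eqref{third} converges
to $-\ii e^{-\sigma_P^2/2}(\kappa_P-\kappa_Q)/6$. Therefore
$\kappa_P=\kappa_Q$.
\end{proof}

\section{Examples}\label{sec:ex}

In all three examples the chains are Bernoulli shifts: every row of
$P$ equals a vector $\mathbf p$, and every row of $Q$ equals a vector
$\mathbf q$. Then $G_P$ is generated by the points $(1,-\log p_i)$,
and
\[
K_P(\theta)=\log\sum_ip_ie^{\theta(1,-\log p_i)},\qquad
\beta_P(s)=\sum_ip_i^s .
\]
The notation $u^{\times j}$ stands for $j$ entries equal to $u$.

\begin{ex}[Hyperbolic, but not quasi-regular]\label{ex1}
Let
\[
\mathbf p=\big(\tfrac14,(\tfrac18)^{\times3},(\tfrac1{32})^{\times12}\big),
\qquad
\mathbf q=\big(\tfrac14,(\tfrac18)^{\times2},(\tfrac1{16})^{\times6},
(\tfrac1{64})^{\times8}\big).
\]
Both cycle groups equal $\mz\times(\log2)\mz$. Measured in bits, the
information of a symbol has mean $7/2$ and variance $3/2$ in both
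cases. So there is a hyperbolic isomorphism, although
$\beta_P(0)=16$ and $\beta_Q(0)=17$. By Proposition
\ref{prop:Schmidt}, no such isomorphism is finitary. The third
cumulants, again in bits, are $3/8$ and $9/8$. By Theorem
\ref{main2}, some isomorphism has $\me D^p<\infty$ for all $p<1$,
while every isomorphism has $\me D=\infty$.
\end{ex}

\begin{ex}[Quasi-regular, with different $\beta$-functions]\label{ex2}
Let
\begin{align*}
\mathbf p&=\big(\tfrac14,(\tfrac18)^{\times2},\tfrac1{16},
(\tfrac1{64})^{\times24},(\tfrac1{256})^{\times16}\big),\\
\mathbf q&=\big(\tfrac14,(\tfrac18)^{\times2},(\tfrac1{32})^{\times8},
(\tfrac1{128})^{\times32}\big).
\end{align*}
The cycle groups are the same as in Example \ref{ex1}. The two laws
of the information in bits differ by the masses $(1,-4,6,-4,1)/16$ at
the points $4,\ldots,8$, and this signed measure annihilates cubic
polynomials. By Corollary \ref{cor} there is a quasi-regular
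isomorphism, whereas $\beta_P(0)=44$ and $\beta_Q(0)=43$.
\end{ex}

\begin{ex}[The scalar invariants are not complete]\label{ex3}
Let $\mathbf u=(u_1,\ldots,u_4)$ be a probability vector whose
entries are linearly independent over $\mq$. They are distinct, so
the functions $\sum_iu_i(\log u_i)^j$, $j=0,1,2$, have linearly
independent gradients at $\mathbf u$. Their common level set
therefore contains an analytic arc through $\mathbf u$. A non-zero
rational linear form does not vanish at $\mathbf u$, so it has only
countably many zeros on this arc. The $\mq$-span $E$ of
$\log u_1,\ldots,\log u_4$ is countable as well. Hence the arc
contains a point $\mathbf v$ with rationally independent entries
whose logarithms do not all lie in $E$. Put
\[
\mathbf p=\tfrac13(\mathbf u,\mathbf u,\mathbf v),\qquad
\mathbf q=\tfrac13(\mathbf u,\mathbf v,\mathbf v).
\]
Then $G_P=G_Q$, $h_P=h_Q$ and $\sigma_P^2=\sigma_Q^2$. Choose a
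$\mq$-linear map $\lambda:\mr\to\mq$ that vanishes on $E$ but not at
every $\log v_i$, and let $\theta:=\lambda\circ\iota$. The derivative
of $K_P-K_Q$ at $0$ in the direction $\theta$ is
\[
\tfrac13\sum_iv_i\,\lambda(\log v_i)~\neq~0 .
\]
By Theorem \ref{main1}, there is no hyperbolic isomorphism.
\end{ex}

\end{document}
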